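# Hofer-Lipschitz Calabi quasimorphisms on every closed surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hamiltonian group of every closed symplectic surface carries a homogeneous Calabi quasimorphism that is Lipschitz in Hofer's metric. This was known only for the sphere. In genus $g\ge2$ the quasimorphism comes from a field summand in the quantum cohomology of $\mathrm{Sym}^{2g-2}\Sigma$, and it can be chosen to induce Py's quasi-state. On the torus we obtain a continuum of linearly independent examples, and an infinite-dimensional space of quasimorphisms that are both Hofer-Lipschitz and $C^0$-continuous.

## 1. Introduction

Throughout, $(\Sigma,\omega)$ is a closed connected symplectic surface of genus $g$ and area $1$.

A *quasimorphism* on a group is a real function $\mu$ whose *defect* $\sup|\mu(ab)-\mu(a)-\mu(b)|$ is finite. It is *homogeneous* if $\mu(a^n)=n\mu(a)$ for all $n\in\mathbb Z$. A homogeneous quasimorphism on $\mathrm{Ham}(\Sigma)$ is *Calabi* if
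$$\mu(\phi_H)=\int_0^1\!\!\int_\Sigma H_t\,\omega\,dt \tag{1.1}$$
whenever $H$ is supported in a displaceable open set. It is *stable* if
$$\mu(\phi_H)-\mu(\phi_K)\le\int_0^1\max(K_t-H_t)\,dt$$
for all mean-zero $H,K$. A stable quasimorphism is $1$-Lipschitz for Hofer's metric $d$.

### Previous results

Entov and Polterovich [EP1] constructed stable Calabi quasimorphisms on $\widetilde{\mathrm{Ham}}$ for $S^2$ and other monotone manifolds with semisimple quantum homology. Ostrover [Os] asked which symplectic manifolds admit Calabi quasimorphisms, and gave non-monotone Lipschitz examples. McDuff observed that a field summand in quantum homology suffices [EP2]. With bulk deformations the method covers all toric manifolds and all point blow-ups [U, FOOO]. It does not apply to a symplectically aspherical manifold, whose quantum homology has no field summand [E].

For surfaces the situation was as follows.

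* On the sphere, Cristofaro-Gardiner, Humilière, Mak, Seyfaddini and Smith [C1] found infinitely many independent quasimorphisms that are both Hofer-Lipschitz and $C^0$-continuous. This answered a question of Entov, Polterovich and Py [EPP]. Mak and Trifa [MT] showed that the corresponding link invariants in positive genus are not quasimorphisms.
* In positive genus, Py [Py1, Py2] constructed Calabi quasimorphisms by topological methods. These constructions give no control in Hofer's metric.
* Khanevsky [Kh] proved that large families of topologically defined quasimorphisms are Hofer-discontinuous. He noted that the only known Hofer-Lipschitz examples on surfaces came from the sphere.

To our knowledge, no nonzero Hofer-Lipschitz homogeneous quasimorphism was known for a closed surface of positive genus, or for any closed symplectically aspherical manifold.

### New results

**Theorem A.** *For every closed connected symplectic surface $\Sigma$, the group $\mathrm{Ham}(\Sigma)$ carries a stable, hence Hofer-Lipschitz, Calabi quasimorphism.*

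The sphere is treated in [EP1]. The other cases follow from the next two theorems.

Let $f$ be a Morse function with distinct critical values. For a saddle $v$ and small $\epsilon$, the component of $f^{-1}[f(v)-\epsilon,f(v)+\epsilon]$ containing $v$ is a pair of pants. Call $v$ *essential* if its three boundary circles are noncontractible. The essential saddles are the trivalent vertices that remain after all trees are pruned from the Reeb graph. For $g\ge2$ there are therefore exactly $2g-2$ of them.

**Theorem B.** *If $g\ge2$, there is a stable homogeneous quasimorphism $\mu$ on $\mathrm{Ham}(\Sigma)$, of defect at most $4/(g-1)$, with the following properties.*

1. *Equation (1.1) holds whenever $H$ is supported in an embedded disc, of any area. In particular $\mu$ is Calabi.*
2. *For every Morse function $f$ with distinct critical values,*
$$\mu(\phi_f)=\int_\Sigma f\,\omega-\frac1{2g-2}\sum_{v\ \mathrm{essential}}f(v).$$

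The formula in (2) is the one Py obtained for his quasimorphism [Py1]. Thus Py's quasi-state, the average over the essential saddles [R], is induced by a stable quasimorphism.

**Theorem C.** *For each $0<\lambda\le1$ there is a stable homogeneous quasimorphism $\mu_\lambda$ on $\mathrm{Ham}(T^2)$ satisfying (1.1) whenever $H$ is supported in a disc of area less than $\lambda$. The $\mu_\lambda$ are linearly independent, and they are Calabi for $\lambda\ge\frac12$. The differences $\mu_\lambda-\mu_1$ are both Hofer-Lipschitz and $C^0$-continuous.*

This answers the Entov–Polterovich–Py question for the torus. Theorem A also shows that large commutator length persists under large Hofer perturbations.

**Corollary D.** *There is a constant $D=D(\Sigma)$ with the following property. If $H$ is supported in a displaceable open set and $\psi\in\mathrm{Ham}(\Sigma)$ is a product of $m$ commutators, then for all $n\ge1$*
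$$d(\phi_H^{\,n},\psi)\ \ge\ n\left|\int_0^1\!\!\int_\Sigma H_t\,\omega\,dt\right|-2mD .$$

Indeed, if $D$ is the defect of the quasimorphism in Theorem A, then $|\mu(\psi)|\le 2mD$.

We do not determine whether the Hofer-Lipschitz quasimorphisms form an infinite-dimensional space when $g\ge2$.

### Method

On the torus, we lift a Hamiltonian to the plane, cut it off on a large disc, and regard that disc as a punctured sphere. Suitably scaled, the quasimorphisms of [C1] have uniformly bounded defect, and the cutoff error disappears in the limit.

This fails in the hyperbolic plane, where a collar occupies a fixed proportion of a large disc. For $g\ge2$ we use $X=\mathrm{Sym}^{2g-2}\Sigma$ instead. The canonical linear system $\mathbb P^{g-1}\subset X$ produces a field summand in $QH^*(X)$. The group $\mathrm{Ham}(\Sigma)$ acts on $X$ only by homeomorphisms, but we construct Kähler forms for which the action is asymptotically Hamiltonian.

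The use of symmetric products in this subject comes from [MS, C1, PS]. Their quantum cohomology was studied by Bertram and Thaddeus [BT], and our summand is suggested by Toda's semiorthogonal decompositions [T]. For $g=2$, $X$ is a blown-up abelian surface and the summand is McDuff's [EP2]. Our Kähler forms play the role of the smoothings in [Pe], with additional control along the diagonal.

## 2. Preliminaries

Let $M$ be a closed connected symplectic manifold. Write $Y_H$ for the Hamiltonian vector field of $H$, $\phi_H^t$ for its flow, and $\|\cdot\|$ for the uniform norm. The space $\mathcal H(M)=C^\infty([0,1]\times M)$ is a group under
$$(H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1}.$$
Let $\langle H\rangle$ be the mean of $H$ over $[0,1]\times M$. Let $\mathcal K$ be the kernel of the homomorphism
$$H\mapsto(\tilde\phi_H,\langle H\rangle)\in\widetilde{\mathrm{Ham}}(M)\times\mathbb R .$$

A *stable functional* is a homogeneous quasimorphism $\zeta:\mathcal H(M)\to\mathbb R$ that vanishes on $\mathcal K$ and satisfies
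$$\zeta(H)-\zeta(K)\le\int_0^1\max(H_t-K_t)\,dt. \tag{2.1}$$
A homogeneous quasimorphism that vanishes on a normal subgroup factors through the quotient. Hence
$$\mu(\tilde\phi_H)=\langle H\rangle-\zeta(H)$$
is a stable homogeneous quasimorphism with the same defect. For $g\ge1$ the group $\mathrm{Ham}(\Sigma)$ is simply connected [Po, §7.2], so $\mu$ is defined on $\mathrm{Ham}(\Sigma)$. Equation (1.1) then says that $\zeta(H)=0$.

A stable functional is conjugation invariant and additive on commuting elements. In particular it is additive on Hamiltonians supported in disjoint subsets of $M$. On autonomous functions it is $\mathbb R$-homogeneous and extends continuously to $C(M)$. If its defect is at most $D$, then by [EPZ]
$$|\zeta(F+G)-\zeta(F)-\zeta(G)|\le\sqrt{2D\,\|\{F,G\}\|}\qquad(F,G\in C^\infty(M)). \tag{2.2}$$

**Variation formula.** Let $H_s\in\mathcal H(M)$, $s\in[0,1]$, be a smooth family with $H_0=0$. Define $F_{s,t}$ by
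$$F_{s,t}\circ\phi^t_{H_s}=\int_0^t\partial_sH_{s,u}\circ\phi^u_{H_s}\,du,\qquad\text{so that}\qquad \partial_sH=\partial_tF+Y_HF. \tag{2.3}$$
It is standard that $G_s=F_{s,1}$ generates the path $s\mapsto\phi^1_{H_s}$. We call $G$ the *endpoint Hamiltonian* of the family. It satisfies $\tilde\phi_G=\tilde\phi_{H_1}$ and $\langle G\rangle=\langle H_1\rangle$. So every stable functional takes the same value on $G$ and $H_1$.

Every $H\in\mathcal K$ is the end $H_1$ of such a family lying in $\mathcal K$. The endpoint Hamiltonian of that family is zero, because each $G_s$ is constant with mean $\partial_s\langle H_s\rangle=0$.

**Lemma 2.1.** *Let $g\ge1$. If a stable functional on $\Sigma$ vanishes on all Hamiltonians supported in discs of area less than $\frac12$, then the associated $\mu$ is Calabi.*

*Proof.* Let $H$ be supported in a displaceable open set $U$. Choose a compact subsurface $W\subset U$ containing the support in its interior. Noncontractible simple closed curves are not displaceable, so every simple closed curve in $W$ bounds a disc in $\Sigma$.

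The discs bounded by the components of $\partial W$ are nested or disjoint. The maximal ones cover $W$. Otherwise their complement, which is connected and has positive genus, would lie in $W$.

A map displacing $U$ displaces the boundary of each of these discs. Since discs of equal area cannot be strictly nested, it displaces the disc itself. So each disc has area less than $\frac12$, and additivity gives $\zeta(H)=0$. ∎

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$.

## 3. The torus

We use the following result, in the form stated in [C2, §2.2].

**Theorem 3.1** ([C1, Theorems 7.6 and 7.7]). *For each $m\ge1$, the sphere of area $1$ carries a stable functional $\zeta_m$ of defect at most $2/m$ with the following property. If disjoint circles $L_1,\dots,L_m$ cut the sphere into regions of equal area, then*
$$\frac1m\sum_i\int_0^1\min_{L_i}H_t\,dt\ \le\ \zeta_m(H)\ \le\ \frac1m\sum_i\int_0^1\max_{L_i}H_t\,dt. \tag{3.1}$$

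Fix $\lambda$, and let $S_m$ be the sphere of area $a=(m+1)\lambda$. Replace $\zeta_m(H)$ by $a\zeta_m(H/a)$. This gives a stable functional on $S_m$, still called $\zeta_m$, which satisfies (3.1) and has defect at most $4\lambda$.

Identify $S_m$ minus a point with the round disc $B(R_m)\subset\mathbb R^2$ of the same area. Take for $L_i$ the centred circle enclosing area $i\lambda$. For fixed $r$, only $O(\sqrt m)$ of these circles lie outside $B(R_m-r)$.

Call a sequence $G^m\in\mathcal H(S_m)$ *negligible* if it is uniformly bounded and $G^m$ vanishes on $B(R_m-r)$ for some fixed $r$. By (3.1),
$$\zeta_m(G^m)\to0\quad\text{for every negligible sequence.} \tag{3.2}$$

Choose smooth cutoffs $0\le\chi_m\le1$, compactly supported in $B(R_m)$ and equal to $1$ on $B(R_m-1)$. For a Hamiltonian $H$ on $T^2=\mathbb R^2/\mathbb Z^2$ with lift $\tilde H$, put
$$E_mH=\chi_m\tilde H,\qquad c(H)=\lim_{\mathcal U}\zeta_m(E_mH).$$
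The flow of $\tilde H$ has bounded speed. So for $r$ large, depending only on $H$, the flows of $E_mH$ and $\tilde H$ agree on $B(R_m-r)$ for $0\le t\le1$. The same holds for their inverses.

**Step 1: $c$ is a quasimorphism.** We have $E_mH\#E_mK=E_m(H\#K)\#G^m$, where
$$G^m_t=\big(E_mH\#E_mK-E_m(H\#K)\big)_t\circ\phi^t_{E_m(H\#K)}.$$
This function is bounded by $2\|H\|+2\|K\|$. By the preceding remark the sequence $G^m$ is negligible. Hence $c$ has defect at most $8\lambda$.

**Step 2: $c$ vanishes on $\mathcal K$.** Let $H_s$ be a family in $\mathcal K$ from $0$ to $H$, and let $G^m$ be the endpoint Hamiltonian of $E_mH_s$. By (2.3), $G^m$ is bounded by $\max_s\|\partial_sH_s\|$. For a suitable fixed $r$, it agrees on $B(R_m-r)$ with the lift of the endpoint Hamiltonian of $H_s$, which is zero. Thus $\zeta_m(E_mH)=\zeta_m(G^m)\to0$.

**Step 3: stability.** Let $\zeta^\lambda(H)=\lim_n c(H^{\#n})/n$. This is a homogeneous quasimorphism that vanishes on $\mathcal K$, and $|\zeta^\lambda-c|\le8\lambda$. For a function $b(t)$ of time alone, (3.2) gives $c(b)=\int b$. Since $b$ is central, $\zeta^\lambda(H+b)=\zeta^\lambda(H)+\int b$.

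Suppose $H\le K$. After a common time reparametrization, both vanish near $t=0,1$ and extend periodically in $t$. The Hamiltonian $nH(nt,x)$ equals $H^{\#n}$ modulo $\mathcal K$, and it is at most $nK(nt,x)$. Since $c$ is monotone,
$$n\zeta^\lambda(H)\le n\zeta^\lambda(K)+16\lambda .$$
So $\zeta^\lambda$ is monotone. Together with the previous paragraph this gives (2.1). Let $\mu_\lambda$ be the associated quasimorphism.

**Step 4: radial functions.** Identify a closed embedded disc in $T^2$ symplectically with a round disc. Let $H=h(\pi|z|^2)$ be supported in its interior, with $h$ extended by zero.

The disc has $(m+1)\lambda+O(\sqrt m)$ lifts inside $B(R_m-1)$. The function $E_mH$ is the sum of the corresponding copies of $H$ and a negligible remainder, all with disjoint supports. Each copy is conjugate under $\mathrm{Ham}(S_m)$ to the centred one. By (3.1), $\zeta_m$ takes the value $\frac1m\sum_ih(i\lambda)$ on it. Therefore $c(H)=\lambda\sum_ih(i\lambda)$. This is linear in $h$, so
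$$\zeta^\lambda(H)=\lambda\sum_{i\ge1}h(i\lambda),\qquad \mu_\lambda(\phi_H)=\int_0^1h-\lambda\sum_{i\ge1}h(i\lambda). \tag{3.3}$$

*Proof of Theorem C.* A Hamiltonian supported in a disc of area less than $\lambda$ lies between $\pm h(\pi|z|^2)$ for some $h$ supported in $[0,\lambda)$. By (3.3) and monotonicity, $\zeta^\lambda$ vanishes on it. Lemma 2.1 gives the Calabi property for $\lambda\ge\frac12$.

The torus contains discs of every area less than $1$, so (3.3) applies to all $h\in C_c^\infty(0,1)$. A linear relation among the $\mu_\lambda$ would give one among the measures $dx-\lambda\sum_i\delta_{i\lambda}$ on $(0,1)$. The atom at the smallest $\lambda<1$ occurring in the relation cannot cancel, and the measure for $\lambda=1$ is nonzero. This proves independence.

Finally, by [EPP], a homogeneous quasimorphism on $\mathrm{Ham}(\Sigma)$ is $C^0$-continuous if it vanishes on $\mathrm{Ham}(B)$ for all discs $B$ of area less than some positive constant. This applies to $\mu_\lambda-\mu_1$. ∎

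## 4. A field summand

From now on $g\ge2$ and $k=2g-2$. Choose a complex structure on $\Sigma$ compatible with $\omega$. Let $X=\mathrm{Sym}^k\Sigma$, a projective manifold of complex dimension $k$. Let $\eta\in H^2(X)$ be dual to the hypersurface of divisors containing a given point. Cohomology has rational coefficients.

The fibre of the Abel–Jacobi map $u:X\to\mathrm{Pic}^k\Sigma$ over $L$ is $\mathbb PH^0(L)$. By Riemann–Roch, $u$ is a $\mathbb P^{g-2}$-bundle away from the canonical bundle $K_\Sigma$. The remaining fibre is
$$Z=\mathbb PW\cong\mathbb P^{g-1},\qquad W=H^0(K_\Sigma).$$
Let $z\in H^k(X)$ be its Poincaré dual, and let $I\subset H^*(X)$ be the ideal generated by $H^1(X)$. We use three results of Macdonald [Mac], also recalled in [BT, §2]:

* $H^*(X)$ is generated by $H^1(X)$ and $\eta$;
* $\eta^g\in I$;
* $c_1(X)=(g-1)\eta-\theta$, where $\theta$ is pulled back by $u$.

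Thus $c_1=(g-1)\eta$ on $\pi_2(X)$, and every Kähler form in the class $\eta$ is spherically monotone. All rational curves lie in fibres of $u$. Those of $\eta$-degree one are the lines in these fibres. The quantum cohomology is
$$QH=H^*(X)\otimes\mathbb Q[q^{\pm1}],\qquad\deg q=k,$$
where $q$ records the class of a line.

**Lemma 4.1.** *We have $z\cdot z=(-1)^{g-1}$. The three-point Gromov–Witten invariant of lines is $\langle z,z,z\rangle=-1$.*

*Proof.* For a divisor $D$, the derivative of $u$ at $D$ is the connecting map $H^0(\mathcal O_D(D))\to H^1(\mathcal O)$ of the sequence
$$0\to\mathcal O\to\mathcal O(D)\to\mathcal O_D(D)\to0.$$
At $x\in\mathbb PW$ its kernel is $T_xZ$. By Serre duality its image is the annihilator $x^\perp\subset W^*=H^1(\mathcal O)$. So the normal bundle $N$ of $Z$ has fibres $x^\perp$ and fits into
$$0\to N\to W^*\otimes\mathcal O\to\mathcal O(1)\to0.$$
This gives $z\cdot z=\int_Zc_{g-1}(N)=(-1)^{g-1}$. For a line $\mathbb PV\subset Z$ it also gives
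$$H^0(\mathbb PV,N)=V^\perp,\qquad H^1(\mathbb PV,N)=0.$$
Hence the lines in $Z$ are unobstructed. So are the lines in the other fibres, since those fibres have trivial normal bundle.

It follows that the space $\mathcal M$ of lines with three points $x_1,x_2,x_3$ on them is a compact complex manifold of the expected dimension $3(g-1)$. The class of a line is indecomposable, so the invariant is the intersection number of the evaluation map $\mathcal M\to X^3$ with $Z^3$.

A line meeting $Z$ lies in $Z$. The preimage of $Z^3$ is therefore the bundle $\mathcal M_Z\to\mathrm{Gr}(2,W)$ with fibre $(\mathbb PV)^3$. Its normal bundle in $\mathcal M$ is $V^\perp$, which the derivative of evaluation embeds diagonally in $\bigoplus_ix_i^\perp$. So the intersection is clean, with excess bundle $(\bigoplus_ix_i^\perp)/V^\perp$. The excess intersection formula gives
$$\langle z,z,z\rangle=\int_{\mathcal M_Z}c_{g-2}(V^\perp)^2\prod_{i=1}^3c_1(x_i^\perp/V^\perp).$$
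The line bundle $x_i^\perp/V^\perp=(V/x_i)^*$ has degree $-1$ on $\mathbb PV$. Also $\int_{\mathrm{Gr}(2,W)}c_{g-2}(V^\perp)^2=1$, since exactly one plane contains two general vectors. The integral is $-1$. ∎

**Proposition 4.2.** *The class $e=q^{-2}z*z$ equals $(-1)^g(q^{-1}z-q^{-2}\mathrm{pt})$. It is an idempotent, and $e*QH=\mathbb Q[q^{\pm1}]\,e$.*

*Proof.* By Macdonald's results, $I$ contains $H^j(X)$ for $j>k$, and $I\cap H^k$ has codimension at most one in $H^k$. Since $Z$ is simply connected, $z$ is annihilated by $H^1$. Any class annihilated by $H^1$ is orthogonal to $I$. Since $z\cdot z\ne0$, Poincaré duality gives $H^k=\mathbb Qz\oplus(I\cap H^k)$ and
$$\{a\in H^{\le k}(X):\ H^1\cup a=0\}=\mathbb Qz. \tag{4.1}$$

Quantum multiplication by a class in $H^1$ is the cup product [BT, §1]. By associativity, $z*I=0$, and every coefficient of every product $z*a$ is annihilated by $H^1$. By (4.1), $z*z$ is a combination of $\mathrm{pt}$ and $qz$. Lemma 4.1 determines the coefficients:
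$$z*z=(-1)^{g-1}\mathrm{pt}+(-1)^gqz .$$
Since $\mathrm{pt}\in I$, we get $e*z=(-1)^gq\,e$, and hence $e*e=e$.

We also have $e*I=0$. If $0<\deg a<k$, then (4.1) shows that $z*a$ has no quantum terms. So $z*a=z\cup a\in I$, and $e*a=0$. These cases, together with $1$ and $z$, span $H^*(X)$. ∎

Let $\Omega$ be a Kähler form in the class $\eta$. We use the standard spectral invariants $c(a,H)$ of the monotone manifold $(X,\Omega)$, for nonzero homogeneous $a\in QH$ [EP1, Os, McS]. They depend only on $a$ and $(\tilde\phi_H,\langle H\rangle)$, satisfy (2.1), and are natural under symplectomorphisms. Moreover:

* $c(a*b,H\#K)\le c(a,H)+c(b,K)$;
* $c(tq^ja,H)=c(a,H)-j$ for $t\in\mathbb Q^\times$;
* $c(\sum_j q^ja_j,0)=\max\{-j:a_j\ne0\}$;
* $c(a,\bar H)=-\inf_b c(b,H)$, where $\bar H$ is the inverse of $H$, and $b$ runs over the classes of complementary degree for which $a*b$ has nonzero $q^0\,\mathrm{pt}$ coefficient.

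We also use a theorem of Mak, Sun and Varolgunes [MSV, §1]: the quasi-state $\zeta$ associated with the unit of a field summand of quantum cohomology satisfies $\zeta(F^2)=\zeta(F)^2$ for all continuous $F$. They work over the universal Novikov field. This extension of scalars does not change the spectral invariants [MSV, §2.1].

**Corollary 4.3.** *The formula $\zeta_\Omega(H)=\lim_nc(e,H^{\#n})/n$ defines a stable functional of defect at most $8$, and $\zeta_\Omega(F^2)=\zeta_\Omega(F)^2$ for $F\in C(X)$. It is natural under all symplectomorphisms between manifolds $(X,\Omega)$ of this kind, allowing different complex structures on $\Sigma$.*

*Proof.* We follow the argument of [EP1, EP2]. If $b$ occurs in the duality formula for $e$, then $b*e=tq^2e$ with $t\ne0$. Hence
$$c(e,H)-2=c(b*e,H)\le c(b,H)+c(e,0)=c(b,H)+2.$$
So $c(e,H)+c(e,\bar H)\le4$. The triangle inequality now gives
$$0\le c(e,H)+c(e,K)-c(e,H\#K)\le4.$$
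Consequently $c(e,\cdot)-4\le\zeta_\Omega\le c(e,\cdot)$, and the defect is at most $8$. Stability follows as in Step 3 of §3. By Proposition 4.2, the theorem of [MSV] applies.

Finally, a symplectomorphism respects (4.1) and the intersection form. So it takes $z$ to $\pm z$, and $e$ to $e$. ∎

## 5. An asymptotically Hamiltonian action

Let $\pi:\Sigma^k\to X$ be the quotient map. For $F\in C^\infty(\Sigma)$, define a continuous function on $X$ by
$$SF(x_1+\dots+x_k)=\sum_iF(x_i).$$

**Proposition 5.1.** *For all large $n$ there are*

* *Kähler forms $\Omega_n$ on $X$ in the class $\eta$,*
* *continuous linear maps $T_n:C^\infty(\Sigma)\to C^\infty(X)$, and*
* *continuous linear maps $Y\mapsto Y^{(n)}$ from symplectic vector fields on $\Sigma$ to symplectic vector fields on $(X,\Omega_n)$,*

*such that $(Y_F)^{(n)}=Y_{T_nF}$ and*
$$\|T_nF-SF\|\to0,\qquad\|Y^{(n)}(T_nF)-T_n(YF)\|\to0. \tag{5.1}$$
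*The convergence is uniform for $F$ and $Y$ in $C^\infty$-bounded sets.*

Let $\mathcal D=\{(D,w):w\in D\}\subset X\times\Sigma$ be the universal divisor, and let $\sigma$ be the canonical section of $\mathcal O(\mathcal D)$. Choose a Hermitian metric on this line bundle, with Chern connection $\nabla$ and Chern form $\Theta$. With $dd^c=\frac i{2\pi}\partial\bar\partial$, put
$$\tau_\epsilon=\Theta+dd^c\log(|\sigma|^2+\epsilon)=\frac i{2\pi}\,\frac{\epsilon\,\nabla\sigma\wedge\overline{\nabla\sigma}}{(|\sigma|^2+\epsilon)^2}+\frac{\epsilon}{|\sigma|^2+\epsilon}\,\Theta. \tag{5.2}$$
Integration over $\Sigma$ gives a closed $(1,1)$-form in the class $\eta$ and a smooth function on $X$:
$$\Omega^\epsilon=\int_\Sigma\tau_\epsilon\wedge\omega,\qquad F^\epsilon=\int_\Sigma F\,\tau_\epsilon .$$

Write $\gamma_\epsilon(v)=\Omega^\epsilon(v,Jv)$. For $\xi\in T_D^*X$, put $\gamma_0^*(\xi)=|\pi^*\xi|^2$, computed in the product metric at any point of $\pi^{-1}(D)$. This is a continuous quadratic form on $T^*X$. It is degenerate along the diagonal.

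**Lemma 5.2.** *For small $\epsilon$ the form $\Omega^\epsilon$ is Kähler. As $\epsilon\to0$, the dual metrics $\gamma_\epsilon^*$ converge to $\gamma_0^*$ uniformly on all of $X$.*

*Proof.* Consider arbitrary sequences $\epsilon_n\to0$ and $D_n\to D_0$, and a covector $\xi\in T^*_{D_0}X$. We prove two statements.

**(L)** If $v_n\in T_{D_n}X$ converge to $v$, then $\liminf\gamma_{\epsilon_n}(v_n)\ge2\xi(v)-\gamma_0^*(\xi)$.

**(U)** There are $v_n\in T_{D_n}X$ converging to some $v$, with $\limsup\gamma_{\epsilon_n}(v_n)\le\gamma^*_0(\xi)=\xi(v)$.

*Reduction to a model.* Write $D_0=\sum_am_ap_a$ with the $p_a$ distinct. On disjoint discs $B_a$ choose holomorphic coordinates $w$, centred at $p_a$, such that $\omega$ equals the Euclidean area form $dA$ at $p_a$. A divisor near $D_0$ is a tuple of monic polynomials $P_a$ close to $w^{m_a}$, whose coefficients are coordinates on $X$. A tangent vector $v$ is a tuple of polynomials $Q_a$ of degree less than $m_a$.

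By Dini's theorem, $\int_\Sigma\epsilon(|\sigma|^2+\epsilon)^{-1}\omega\to0$ uniformly on $X$. So for bounded $v$,
$$\gamma_\epsilon(v)=\frac1\pi\int_\Sigma\frac{\epsilon\,|\nabla_v\sigma|^2}{(|\sigma|^2+\epsilon)^2}\,\omega+o(1).$$
For divisors near $D_0$, the complement of the discs contributes $O(\epsilon)$.

On $B_a$ we have $\sigma=P_a(w)\sigma_a$ for a holomorphic frame $\sigma_a$. Thus $\nabla_v\sigma=(Q_a+O(|P_a|))\sigma_a$. The term $O(|P_a|)$ has norm $o(1)$ in the weighted $L^2$ norm above, because
$$\frac{\epsilon|\sigma|^2}{(|\sigma|^2+\epsilon)^2}\le\frac{\epsilon}{|\sigma|^2+\epsilon}.$$
Given $\kappa>0$, shrink the discs so that $|\sigma_a|$ and $\omega/dA$ are nearly constant. Then for large $n$, the number $\gamma_{\epsilon_n}(v_n)$ agrees with $\sum_aI_a$ up to a factor in $[1-\kappa,1+\kappa]$ and an additive $o(1)$, where
$$I_a=\frac1\pi\int_{B_a}\frac{\epsilon'|Q_a|^2}{(|P_a|^2+\epsilon')^2}\,dA=\int_{\mathbb C}\ \sum_{\substack{w\in B_a\\P_a(w)=y}}\left|\frac{Q_a(w)}{P_a'(w)}\right|^2d\nu(y). \tag{5.3}$$
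Here $P_a,Q_a$ represent $D_n,v_n$, and
$$\epsilon'=\frac{\epsilon_n}{|\sigma_a(D_0,p_a)|^2},\qquad d\nu(y)=\frac{\epsilon'\,dA(y)}{\pi(|y|^2+\epsilon')^{2}}.$$
The second equality in (5.3) is the change of variables $y=P_a(w)$. The measures $\nu$ are probability measures concentrating at $0$ as $n\to\infty$. Since $\kappa$ is arbitrary, it suffices to prove (L) and (U) for $\sum_aI_a$.

*Proof of (L).* Write $\xi=(\xi_a)$, extended with constant coefficients. For small $y$ and large $n$, all roots of $P_a-y$ lie in $B_a$. For almost every $y$ they are simple. Their velocities under the variation $Q_a$ are $-Q_a(w)/P_a'(w)$.

So the inner sum in (5.3) is $|\tilde v|^2$, where $\tilde v\in\mathbb C^{m_a}$ is the lift of $Q_a$ at the tuple of roots. In Euclidean norms,
$$|\tilde v|^2\ge2\xi_a(Q_a)-|\pi^*\xi_a|^2 .$$
As $y\to0$ and $n\to\infty$, the tuple of roots tends to the origin. The integrand in (5.3) is nonnegative for all other $y$. Integrating and summing over $a$ proves (L).

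*Proof of (U).* At a lift of $D_0$, the vector dual to $\pi^*\xi$ is fixed by the stabilizer $\prod_a\mathfrak S_{m_a}$. So it moves all $m_a$ points at $p_a$ with the same velocity $b_a\in\mathbb C$. Let $v_n$ be given by $Q_a=-b_aP_a'$. Then $v_n$ converges to the image $v$ of that vector, and
$$\xi(v)=\gamma_0^*(\xi)=\sum_am_a|b_a|^2.$$
By (5.3), $I_a\le m_a|b_a|^2$. This proves (U).

*Conclusion.* If $v\ne0$, the right side of (L) is positive for a suitable small $\xi$. By compactness, the forms $\gamma_\epsilon$ are uniformly positive definite for small $\epsilon$.

Now let $\xi_n\in T^*_{D_n}X$ converge to $\xi$, and use
$$\gamma^*_{\epsilon_n}(\xi_n)=\max_v\big(2\xi_n(v)-\gamma_{\epsilon_n}(v)\big).$$
By (U), the lower limit is at least $\gamma_0^*(\xi)$. The maximizers are bounded. Applying (L) to their convergent subsequences shows that the upper limit is at most $\gamma_0^*(\xi)$. Since the sequences were arbitrary, the convergence is uniform. ∎

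**Lemma 5.3.** *There is a function $r(\delta)\to0$, as $\delta\to0$, such that*
$$\|\pi^*(F^\delta-SF)\|_{C^1(\Sigma^k)}\le r(\delta)\|F\|_{C^2}.$$

*Proof.* The Poincaré–Lelong formula on each $\{D\}\times\Sigma$ gives
$$F^\delta-SF=\int_\Sigma\ell_\delta\,dd^cF,\qquad\ell_\delta=\log(1+\delta/|\sigma|^2).$$
The pullback of $\mathcal D$ to $\Sigma^k\times\Sigma$ is the sum of the divisors $\{x_i=w\}$. Hence
$$|\sigma|\ge C^{-1}\prod_i\mathrm{dist}(x_i,w),\qquad\big|d_x\log|\sigma|^2\big|\le C\sum_i\mathrm{dist}(x_i,w)^{-1}.$$
Also $d_x\ell_\delta=-\delta(|\sigma|^2+\delta)^{-1}d_x\log|\sigma|^2$.

For $\delta\le1$, both $\ell_\delta$ and $|d_x\ell_\delta|$ are therefore bounded by $C'\sum_i\mathrm{dist}(x_i,w)^{-1}$. This bound is integrable in $w$, uniformly in $x$. Both functions tend to zero uniformly where all these distances exceed a fixed positive number. So they tend to zero in $L^1(\Sigma)$, uniformly in $x$. ∎

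*Proof of Proposition 5.1.* Write a closed $1$-form on $\Sigma$ as $\alpha=\alpha_0+dF$ with $\alpha_0$ harmonic. The form $\sum_i\mathrm{pr}_i^*\alpha_0$ descends to a smooth closed form $\hat\alpha_0$ on $X$, namely the pullback by $u$ of a constant form. Put $\alpha^\delta=\hat\alpha_0+dF^\delta$. By Lemma 5.3,
$$\Big\|\pi^*\alpha^\delta-\sum_i\mathrm{pr}_i^*\alpha\Big\|\le Cr(\delta)\|\alpha\|_{C^1}.$$
In a fixed smooth metric on $X$ we also have $\|\alpha^\delta\|\le C_\delta\|\alpha\|_{C^1}$.

Put $\Omega_n=\Omega^{1/n}$, with Poisson tensor $\Pi_n$. The Poisson tensor of a Kähler form is obtained from the dual metric by applying $J$, and $\pi$ is holomorphic. So by Lemma 5.2, $\Pi_n$ converges uniformly to the tensor
$$\Pi_\infty(\xi,\xi')=\Pi_{\Sigma^k}(\pi^*\xi,\pi^*\xi').$$
Choose $\delta_n\to0$ so slowly that $C_{\delta_n}^2\|\Pi_n-\Pi_\infty\|\to0$. Then
$$\big\|\Pi_n(\alpha^{\delta_n},\beta^{\delta_n})-S\big(\Pi_\Sigma(\alpha,\beta)\big)\big\|\to0,$$
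uniformly for $C^1$-bounded closed forms $\alpha,\beta$.

Set $T_nF=F^{\delta_n}$. If $Y$ is $\omega$-dual to $\alpha$, let $Y^{(n)}$ be $\Omega_n$-dual to $\alpha^{\delta_n}$. Taking $\beta=dF$ and applying Lemma 5.3 to $F$ and $YF$ gives (5.1). ∎

**Corollary 5.4.** *Let $\psi_t$ be a symplectic isotopy of $\Sigma$ generated by $Y_t$, and let $\Psi_{n,t}$ be the flow of $Y_t^{(n)}$. Then*
$$\|T_nF\circ\Psi_{n,t}^{-1}-T_n(F\circ\psi_t^{-1})\|\to0,$$
*uniformly for $t\in[0,1]$ and $F$ in a $C^\infty$-bounded set. In particular, for $H,K\in\mathcal H(\Sigma)$,*
$$\|T_nH\#T_nK-T_n(H\#K)\|\to0. \tag{5.4}$$

*Proof.* The function $F_t=F\circ\psi_t^{-1}$ satisfies $\partial_tF_t=-Y_tF_t$. So
$$\frac d{dt}\big(T_nF_t\circ\Psi_{n,t}\big)=\big(Y_t^{(n)}T_nF_t-T_n(Y_tF_t)\big)\circ\Psi_{n,t}.$$
The right side tends to zero uniformly by (5.1). Integrate in $t$. ∎

## 6. The quasimorphism in genus at least two

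Write $\zeta_n=\zeta_{\Omega_n}$, and define
$$\zeta_\Sigma(H)=\frac1k\lim_{\mathcal U}\zeta_n(T_nH),\qquad H\in\mathcal H(\Sigma).$$

**Proposition 6.1.** *$\zeta_\Sigma$ is a stable functional of defect at most $4/(g-1)$. On autonomous functions it is invariant under symplectic isotopies.*

*Proof.* Inequality (2.1) follows from (5.1), since $\max S(H_t-K_t)=k\max(H_t-K_t)$. By (5.4) and Corollary 4.3, the defect is at most $8/k$.

Left multiplication in $\mathcal H(X)$ is an isometry for the uniform norm. So (5.4) and induction give $\|T_n(H^{\#m})-(T_nH)^{\#m}\|\to0$ for each $m\ge1$. This proves homogeneity.

Let $H_s$ be a family in $\mathcal K$ from $0$ to $H$, and let $F$ be as in (2.3). Then $F_{s,0}=F_{s,1}=0$. By (5.1),
$$\partial_sT_nH=\partial_tT_nF+Y_{T_nH}(T_nF)+o(1)$$
uniformly. Integrating along the flow of $T_nH_s$ shows that the endpoint Hamiltonian of this family tends to zero uniformly. Hence $\zeta_n(T_nH)\to0$, and $\zeta_\Sigma$ vanishes on $\mathcal K$.

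The last assertion follows from Corollary 5.4 and the naturality of $\zeta_n$. ∎

To compute $\zeta_\Sigma$, put
$$\zeta_X(F)=\lim_{\mathcal U}\zeta_n(F),\qquad F\in C(X).$$
This functional is monotone, $\mathbb R$-homogeneous and $1$-Lipschitz. It satisfies $\zeta_X(1)=1$ and $\zeta_X(F^2)=\zeta_X(F)^2$. For $f\in C^\infty(\Sigma)$ we have $\zeta_\Sigma(f)=\zeta_X(Sf)/k$.

Consider finitely many disjoint closed annuli in $\Sigma$, each nonseparating and each smoothly fibred by circles. Collapse each circle, and the closure of each complementary component, to a point. This gives a map $p:\Sigma\to\Gamma$ onto a graph whose edges correspond to the annuli. Through $p$ we regard $C(\mathrm{Sym}^k\Gamma)$ as a subalgebra of $C(X)$.

**Lemma 6.2.** *On $C(\mathrm{Sym}^k\Gamma)$, the functional $\zeta_X$ is evaluation at a divisor $D_\Gamma$ supported on the vertices of $\Gamma$.*

*Proof.* The smooth functions on $\Sigma$ that factor through $p$ form a Poisson-commutative algebra $\mathcal A$, dense in $C(\Gamma)$. Let $\mathcal B$ be the algebra generated by the functions $Sf$ with $f\in\mathcal A$. By Stone–Weierstrass, $\mathcal B$ is dense in $C(\mathrm{Sym}^k\Gamma)$.

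Write $F,G\in\mathcal B$ as polynomials in functions $Sf_i$. Let $F_n,G_n$ be the same polynomials in the $T_nf_i$. By (5.1) and the Leibniz rule, $F_n\to F$, $G_n\to G$ and $\{F_n,G_n\}_{\Omega_n}\to0$ uniformly. By (2.2) with $D=8$, $\zeta_X$ is additive on $\mathcal B$.

By continuity $\zeta_X$ is linear on $C(\mathrm{Sym}^k\Gamma)$. It preserves squares, so it is multiplicative. It is therefore evaluation at some divisor $D_\Gamma=y_1+\dots+y_k$, and
$$\zeta_\Sigma(f)=\frac1k\sum_if(y_i)\qquad(f\in\mathcal A).$$

Suppose that $y_1$ lies in an open edge, and use action-angle coordinates on the corresponding annulus. Since the annulus is nonseparating, its angular form extends to a closed $1$-form on $\Sigma$. The dual symplectic flow translates the action coordinate.

Choose a narrow bump function $f\ge0$ on the edge with $f(y_1)>0$. We can arrange that a small translate $f'$ of $f$ is supported in the open edge and vanishes at every $y_i$. Then $\zeta_\Sigma(f)>0=\zeta_\Sigma(f')$. This contradicts Proposition 6.1. ∎

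*Proof of Theorem A for $g\ge2$.* Every closed embedded disc lies in the interior of a nonseparating annulus. Use this annulus to define $\Gamma$. If $H$ is supported in the disc, then $-f\le H\le f$ for some $f\in\mathcal A$ supported in the interior of the annulus. Lemma 6.2 gives $\zeta_\Sigma(\pm f)=0$, so $\zeta_\Sigma(H)=0$. Lemma 2.1 now applies. ∎

Thus $\zeta_\Sigma$ already has every property in Theorem B except possibly (2).

## 7. Py's formula

Let $\mathrm{Conf}\subset X$ be the open set of divisors with $k$ distinct points. As a smooth manifold, it does not depend on the complex structure.

**Lemma 7.1.** *If $\rho$ is continuous with compact support in $\mathrm{Conf}$, then $\zeta_X(\rho)$ is independent of the complex structure on $\Sigma$ and of the Hermitian metric on $\mathcal O(\mathcal D)$.*

*Proof.* Join two choices by a smooth path. Local holomorphic coordinates on $\Sigma$ can be chosen to depend smoothly on the parameter $t$. So the symmetric products form a smooth bundle $\mathcal X\to[0,1]$ containing $\mathrm{Conf}\times[0,1]$. The universal line bundles and their sections assemble over $\mathcal X\times\Sigma$.

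Extend the Chern connections to a unitary connection. The last expression in (5.2) then defines a form $\tau_\epsilon$ on $\mathcal X\times\Sigma$. It is closed, because it equals
$$\Theta+\frac1{2\pi}\,d\,\frac{\mathrm{Im}(\bar\sigma\nabla\sigma)}{|\sigma|^2+\epsilon}.$$
The closed form $\tilde\Omega^\epsilon=\int_\Sigma\tau_\epsilon\wedge\omega$ restricts to $\Omega^\epsilon$ on each fibre of $\mathcal X$. The proof of Lemma 5.2 is unchanged if $t$ also varies along the sequences. So for small $\epsilon$ all these restrictions are symplectic. Parallel transport along $\ker\tilde\Omega^\epsilon$ gives a symplectomorphism $\Psi_\epsilon$ between the two end fibres.

Over $\mathrm{Conf}\times[0,1]$, the zeros $x_1,\dots,x_k$ of $\sigma$ on $\Sigma$ are nondegenerate. The change of variables used in (5.3) shows that $\tilde\Omega^\epsilon\to\sum_ix_i^*\omega$ locally uniformly there. The kernel of the limit is spanned by $\partial_t$.

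Hence $\Psi_\epsilon$ and $\Psi_\epsilon^{-1}$ tend to the identity uniformly on compact subsets of $\mathrm{Conf}$. It follows that $\|\rho\circ\Psi_\epsilon-\rho\|\to0$. The naturality in Corollary 4.3 finishes the proof. ∎

**Lemma 7.2.** *Let $P\subset\Sigma$ be a pair of pants whose boundary circles are each nonseparating. If $f\ge0$ on $\Sigma$ and $f\ge1$ on $P$, then $\zeta_\Sigma(f)\ge1/k$.*

*Proof.* We first treat a symmetric model. Take a cycle with $k$ vertices and double every second edge. The resulting trivalent graph $\Gamma$ has first Betti number $g$ and no separating edge. Draw it symmetrically in a plane in $\mathbb R^3$, so that a finite group $G$ of rotations acts transitively on its vertices. Let $\Sigma_0$ be the boundary of a $G$-invariant regular neighbourhood. It has an equivariant map $p:\Sigma_0\to\Gamma$ as in Lemma 6.2.

Choose the area form, the complex structure and the Hermitian metric to be $G$-invariant. Then $G$ preserves every $\Omega_n$, so it preserves $\zeta_X$ and $D_\Gamma$. The divisor $D_\Gamma$ has degree $k$ and is supported on the $k$ vertices. By transitivity, it contains each vertex exactly once.

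Let $P_1,\dots,P_k$ be the disjoint pairs of pants lying over small symmetric neighbourhoods of the vertices. Choose a continuous $\rho:\mathrm{Sym}^k\Gamma\to[0,1]$ with $\rho(D_\Gamma)=1$, supported on divisors with one point in each of these neighbourhoods. Then $\zeta_X(\rho)=1$. By Lemma 7.1, this holds for every complex structure and Hermitian metric.

Now return to $P$. Its complement is connected, since otherwise one of its three boundary circles would separate. Shrinking $P$, we may assume that its area is less than $1/k$. Choose the invariant area form on $\Sigma_0$ to have total area $1$ and to give $P_1$ the area of $P$. By the classification of surfaces and Moser's theorem, $(\Sigma,P)$ is symplectomorphic to $(\Sigma_0,P_1)$. Under this identification $Sf\ge\rho$, so $k\zeta_\Sigma(f)\ge1$. ∎

To deal with separating curves, we pass to a cover. Let $\varpi:\hat\Sigma\to\Sigma$ be the cover with deck group $H_1(\Sigma;\mathbb Z/2)$, of degree $N=2^{2g}$. Give it the area form $\varpi^*\omega/N$. Its genus $\hat g$ satisfies $\hat g-1=N(g-1)$.

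**Lemma 7.3.** *If $P\subset\Sigma$ is a pair of pants with noncontractible boundary circles, then $\varpi^{-1}(P)$ can be cut into $N$ pairs of pants whose boundary circles are each nonseparating in $\hat\Sigma$.*

*Proof.* We first show that every lift of a noncontractible simple closed curve $C$ is nonseparating. If $C$ is nonseparating, a lift projects to a nonzero multiple of $[C]$ in integral homology. If $C$ separates, its two sides give a splitting $H_1(\Sigma;\mathbb Z/2)=V_1\oplus V_2$ with both summands nonzero. The dual graph of $\varpi^{-1}(C)$ is then the complete bipartite graph on $V_1\sqcup V_2$, which has no separating edge.

Now cut up the components of $\varpi^{-1}(P)$ inductively. If a piece has positive genus, cut along a curve that does not separate it. If a piece is planar with at least four boundary circles, consider the oriented classes in $H_1(\hat\Sigma;\mathbb Z)$ of three of them. These are nonzero, so some two have nonzero sum. Cut along a curve enclosing those two.

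Every cut is nonseparating in $\hat\Sigma$. The process ends with $-\chi(\varpi^{-1}P)=N$ pairs of pants. ∎

*Proof of Theorem B.* The Hamiltonian $H\circ\varpi/N$ generates the lift of the flow of $H$. So $H\mapsto H\circ\varpi/N$ is a homomorphism that takes $\mathcal K$ into $\mathcal K$. Define
$$\zeta(H)=N\,\zeta_{\hat\Sigma}(H\circ\varpi/N).$$
This is a stable functional of defect at most $4N/(\hat g-1)=4/(g-1)$. A disc lifts to a disjoint union of discs, so §6 and additivity give (1).

For autonomous $f$ we have $\zeta(f)=\zeta_{\hat\Sigma}(f\circ\varpi)$. Suppose that $f\ge0$, and that $f\ge1$ on a pair of pants $P$ with noncontractible boundary circles. Then $f\circ\varpi$ dominates a sum of $N$ disjointly supported nonnegative functions, each equal to $1$ on a slightly shrunken pair of pants from Lemma 7.3. By additivity and Lemma 7.2,
$$\zeta(f)\ge\frac N{2\hat g-2}=\frac1{2g-2}. \tag{7.1}$$

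Finally, let $f$ be Morse with distinct critical values. The functional $h\mapsto\zeta(h\circ f)$ is linear, positive and normalized. So it is integration against a probability measure $\nu$ on $\mathbb R$.

For an essential saddle $v$, apply (7.1) to $h\circ f$, where $h$ is a narrow bump function equal to $1$ near $f(v)$. This gives $\nu(\{f(v)\})\ge1/(2g-2)$. There are $2g-2$ essential saddles, with distinct values, so these atoms exhaust $\nu$. Hence
$$\zeta(f)=\frac1{2g-2}\sum_{v\ \mathrm{essential}}f(v),$$
which is (2). ∎
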